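\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\E}{{\rm E}}
\newcommand{\En}{{\cal E}}
\newcommand{\tr}{{\rm Trace}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\1}{{\bf 1}}

\title{Rudin's inequality for dissociated sets in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group. A set $S\subset G$ is dissociated if
$s_1^{-1}s_2\cdots s_{2m-1}^{-1}s_{2m}\neq e$ for all $m\geq1$ and all
distinct $s_1,\ldots,s_{2m}\in S$. Let $\beta(p)$ be the least constant
such that $\|g\|_p\leq\beta(p)\|g\|_2$ for every $G$ and every element
$g$ of its group algebra supported on a dissociated set. For abelian
groups the best constant has order $\sqrt p$, by Rudin's inequality. For
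general groups, Pisier proved $\beta(p)=O(p)$. We determine the growth
exponent by showing
$$c\sqrt p\leq\beta(p)\leq C\sqrt p\,\log^2p.$$
We also prove that, for fixed $k$, a properly edge-colored graph with
maximum degree $d$ and no rainbow cycle has at most $((2k-1)!!+o(1))d^k$
closed walks of length $2k$ at each vertex. The hypercube attains this
bound.
\end{abstract}

\section{Introduction}
Rudin's inequality \cite{rudin} is a basic tool in harmonic analysis and
additive combinatorics \cite{chang,tv}. It says that a Fourier series
with dissociated spectrum has $L^p$-norm at most $C\sqrt p$ times its
$L^2$-norm. Conditions of this kind in nonabelian groups were studied by
Harcharras \cite{har} and Pisier \cite{pisier}. The usual proof, by Riesz
products, depends on commutativity and does not carry over.

Let $G$ be any group. For $x=\sum_g x(g)g$ in ${\mathbb C}[G]$, put
$x^*=\sum_g\overline{x(g)}g^{-1}$ and $\tau(x)=x(e)$. We let $x$ act on
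$\ell^2(G)$ by left multiplication, and define
$$\|x\|_p=\tau\left((x^*x)^{p/2}\right)^{1/p}.$$
For even $p$, the trace $\|x\|_p^p$ is a weighted count of closed walks of
length $p$. For abelian $G$, $\|x\|_p$ is the $L^p$-norm of the Fourier
transform. Call $S\subset G$ {\em dissociated} if
\begin{equation}\label{eq:diss}
s_1^{-1}s_2s_3^{-1}s_4\cdots s_{2m-1}^{-1}s_{2m}\neq e
\end{equation}
whenever $m\geq 1$ and $s_1,\ldots,s_{2m}\in S$ are distinct. Some authors
forbid all patterns of signs, and our results then apply a fortiori. Let
$\beta(p)$ be the supremum of $\|g\|_p/\|g\|_2$ over all groups and all
nonzero $g$ with dissociated support.

A basis of ${\mathbb Z}_2^N$ and the central limit theorem give
$\beta(p)\geq c\sqrt p$. In 2000, Pisier \cite{pisier} used M\"obius
inversion on partitions to prove
\begin{equation}\label{eq:pisier}
\beta(p)\leq\frac{3\pi}{2}\,p\quad\mbox{ for even }p.
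\end{equation}
His theorem allows operator coefficients and uses (\ref{eq:diss}) only for
$2m=p$. To our knowledge, no bound of smaller order has been obtained for
$\beta(p)$.

The same gap appears in extremal graph theory. A cycle in an edge-colored
graph is {\em rainbow} if its edges have distinct colors. Take two copies
of $G$, and join $u$ in the first copy to $su$ in the second by an edge of
color $s$, for each $s\in S$. The resulting graph $H_S$ is properly
edge-colored. It has no rainbow cycle exactly when $S$ is dissociated.

Keevash, Mubayi, Sudakov, and Verstra\"ete \cite{kmsv} asked how dense a
properly colored $n$-vertex graph without rainbow cycles can be. Janzer
\cite{janzer} approached this by counting closed walks. Refinements by
Janzer and Sudakov \cite{js} and by Kim, Lee, Liu, and Tran \cite{kllt}
show that such a graph, if $d$-regular, has at most $(Ck^2d)^k$ closed
walks of length $2k$ per vertex on average. This matches
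(\ref{eq:pisier}). Alon, Buci\'c, Sauermann, Zakharov, and Zamir
\cite{abszz} used expansion to bound the average degree by
$O(\log n\log\log n)$. Applied to a ball in $H_S$, their theorem gives
the constant $O(\sqrt{p\log|S|\log(p\log|S|)})$, which is unbounded in
$|S|$.

Our main theorem shows that Rudin's exponent is the correct one for all
groups.

\begin{theorem}\label{t1}
There is an absolute constant $C$ such that, for every group $G$, every
finite dissociated set $S\subset G$, all complex numbers $a_s$, and all
$p\geq2$,
$$\Big\|\sum_{s\in S}a_ss\Big\|_p\leq
C\sqrt p\,\log^2p\,\Big(\sum_{s\in S}|a_s|^2\Big)^{1/2}.$$
In particular, $\beta(p)=p^{1/2+o(1)}$.
\end{theorem}

\begin{remark}
We do not prove $\beta(p)=O(\sqrt p)$. If $G$ is finite, then
$\|\sum_{s\in S}s\|_p\geq|S||G|^{-1/p}$. That bound would therefore give
$|S|=O(\log|G|)$, the group case of the rainbow cycle conjecture
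\cite[Conjecture 8.1]{mont}. The theorem of \cite{abszz} is an input to
our proof, and we do not improve it.
\end{remark}

For walks of fixed length, we remove the logarithm and find the best
constant.

\begin{theorem}\label{t2}
Fix $k\geq1$ and let $d\to\infty$. In a properly edge-colored graph with
maximum degree at most $d$ and no rainbow cycle, the number of closed
walks of length $2k$ starting at any given vertex is at most
$$\left((2k-1)!!+o(1)\right)d^k.$$
\end{theorem}

The $d$-dimensional hypercube, colored by directions, attains this bound.
Applied to $H_S$, the theorem says that, as $|S|\to\infty$, each even
moment of $|S|^{-1/2}\sum_{s\in S}s$ is asymptotically at most that of a
standard Gaussian, uniformly over all groups.

Section 2 collects the basic lemmas. Theorem \ref{t1} is proved in
Section 3, and Theorem \ref{t2} in Section 4.

\section{Notation and Lemmas}
Logarithms are natural unless a base is shown. The letters $c,C$ denote
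positive absolute constants that may change between occurrences; $c$ is
also used for colors. The norm of a matrix is its spectral norm. The norm
of a weighted bipartite graph is that of its biadjacency matrix.

\subsection{Graphs without rainbow cycles}
A graph is {\em admissible} if it is properly edge-colored and has no
rainbow cycle. A nonempty closed walk whose steps have distinct colors
contains a rainbow cycle. Hence admissibility is preserved by splitting
vertices and by taking the bipartite double cover.

\begin{theorem}[\cite{abszz}]\label{t:abszz}
There is an absolute constant $C_0$ with the following property. Put
$D(n)=C_0\log n\log\log n$ for $n\geq16$. Every admissible graph $H$ on at
most $n$ vertices satisfies $|E(H)|\leq D(n)|V(H)|$.
\end{theorem}

The next lemma is a weighted form of the familiar bound on the spectral
radius in terms of degeneracy \cite{hayes,dm}.

\begin{lemma}\label{l:norm}
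Consider a finite weighted bipartite graph.
\begin{enumerate}
\item Suppose the degrees on one side are at most $\delta$, and the
squared weights at each vertex of the other side sum to at most
$\sigma^2$. Then the norm is at most $\sigma\sqrt\delta$.
\item Suppose the graph is admissible, has at most $n$ vertices, and the
squared weights at every vertex sum to at most $\sigma^2$. Then the norm
is at most $2\sigma\sqrt{2D(n)}$.
\end{enumerate}
\end{lemma}
{\bf Proof:} The first item follows from
$\sum_b(\sum_aw_{ab}v_a)^2\leq\delta\sum_{a,b}w_{ab}^2v_a^2$. For the
second, repeatedly delete a vertex of degree at most $2D(n)$. Split the
edges into two sets according to the side of the endpoint deleted first.
The first item applies to each set. \hfill$\square$

\medskip
A {\em $(\delta,\Lambda)$-graph} is a finite admissible bipartite graph
with sides $A$ and $B\neq\emptyset$, such that $|A|\leq|B|/\Lambda$ and
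every vertex of $B$ has degree at least $\delta$. Here $\delta$ is a
positive integer and $\Lambda\geq1$. We call $B$ the {\em large side}.

\begin{lemma}\label{l:peel}
Let $H$ be an admissible bipartite graph with sides $X,Y$ and at most $n$
vertices. Suppose $H$ contains no $(\delta_1,\Lambda)$-graph with large
side in $Y$, and no $(\delta_2,\Lambda)$-graph with large side in $X$.
Then $E(H)$ has a partition $E_1\cup E_2\cup E_3$ such that
\begin{enumerate}
\item vertices of $Y$ have degree less than $\delta_1$ in $E_1$;
\item vertices of $X$ have degree less than $\delta_2$ in $E_2$;
\item all vertices have degree less than $2D(n)\Lambda$ in $E_3$.
\end{enumerate}
\end{lemma}
{\bf Proof:} As long as possible, delete a vertex of $Y$ of degree less
than $\delta_1$ and put its edges in $E_1$, or delete a vertex of $X$ of
degree less than $2D(n)\Lambda$ and put its edges in $E'$. If a nonempty
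graph with sides $A\subset X$ and $B\subset Y$ remained, Theorem
\ref{t:abszz} would give $2\Lambda|A|\leq|A|+|B|$. It would be a
$(\delta_1,\Lambda)$-graph. Thus $E(H)=E_1\cup E'$. The same procedure,
applied to $E'$ with the sides exchanged, splits it into $E_2$ and $E_3$.
\hfill$\square$

\subsection{Random products of Markov kernels}
Consider a finite properly colored graph, a positive probability measure
$\pi$ on its vertices, and edge weights $q_{uv}\geq0$. Assume that, for
some $\delta\geq1$,
\begin{equation}\label{eq:rates}
q_{uv}\leq\min\{\pi_u,\pi_v\},\qquad \sum_uq_{uv}\leq\delta\pi_v.
\end{equation}
In this setting $\|\cdot\|$ and $\|\cdot\|_1$ are the norms of $L^2(\pi)$
and $L^1(\pi)$. If $v$ lies on an edge $uv$ of color $c$, put
$$L_ch(v)=\frac{q_{uv}}{\pi_v}(h(v)-h(u)).$$
Otherwise put $L_ch(v)=0$. Define
$$\En_c(h)=\langle h,L_ch\rangle,\qquad
\En(h)=\sum_c\En_c(h)=\sum_{uv}q_{uv}(h(u)-h(v))^2.$$
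Each $L_c$ is self-adjoint with spectrum in $[0,2]$, so
\begin{equation}\label{eq:Lc}
\|L_ch\|^2\leq2\En_c(h)\leq4\|h\|^2.
\end{equation}
Set $\eta=1/10$ and $Q_c=I-\eta L_c$. Then $Q_c$ is a reversible Markov
kernel, which either stays put or moves along an edge of color $c$.

\begin{lemma}\label{l:random}
Suppose that $\kappa\geq12$, $R>0$, and
$\En(h)\geq\kappa(\|h\|^2-R\|h\|_1^2)$ for all $h$. Let $T$ be the product
of all the $Q_c$ in a uniformly random order. Then
$$\E\|Th\|^2\leq C\left(e^{-\kappa/120}\|h\|^2
+R\delta^\kappa\|h\|_1^2\right).$$
\end{lemma}
{\bf Proof:} The difficulty is that the energy may sit on colors which
have already been used. We control it by tracking higher differences of
the product, in the spirit of the Efron--Stein inequality.

Give the colors independent exponential clocks of rate $1$, each ringing
once. Let $U_s$ be the set of colors which have rung by time $s$. For
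$F\subset U_s$, form $h^F$ by applying to $h$ one operator for each
$c\in U_s$, in order of ringing: $\eta L_c$ if $c\in F$, and $Q_c$
otherwise. Put
$$a_i(s)=\E\sum_{|F|=i}\|h^F\|^2,\qquad
b_i(s)=\E\sum_{|F|=i}\|h^F\|_1.$$
When $c$ rings, each $g=h^F$ is replaced by $Q_cg$, and the new function
$h^{F\cup\{c\}}=\eta L_cg$ appears. By (\ref{eq:Lc}),
\begin{equation}\label{eq:diss1}
\|Q_cg\|^2+4\|\eta L_cg\|^2\leq\|g\|^2-\eta\En_c(g).
\end{equation}
Hence $\sum_i4^ia_i$ is non-increasing, and $a_i\leq4^{-i}\|h\|^2$.

Both $Q_c$ and $\eta L_c$ contract $L^1$, and
$\sum_c\|L_cg\|_1\leq2\delta\|g\|_1$. Thus $b_0\leq\|h\|_1$ and
$b_i'\leq\delta b_{i-1}$, so $b_i\leq\delta^i\|h\|_1/i!$ for $s\leq1$. Let
$r=\lfloor\kappa/12\rfloor$. Since $\|h^F\|_1\leq\|h\|_1$, we get
\begin{equation}\label{eq:l1}
\E\sum_{|F|\leq r}\|h^F\|_1^2\leq b:=3\delta^r\|h\|_1^2.
\end{equation}

Let $\Phi=\sum_{i\leq r}a_i$ and
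$W=\E\sum_{|F|\leq r}\sum_{c\notin U_s}\En_c(h^F)$. Inequality
(\ref{eq:diss1}) gives $\Phi'\leq-\eta W$. We now bound the energy of the
colors in $U_s$, for $s\leq1/2$. If $c\in F$, we use
$\En_c(h^F)\leq2\|h^F\|^2$. If $c\in U_s\setminus F$, let $h^F_{-c}$ be
the function obtained by omitting the factor of color $c$. Then
$h^F=h^F_{-c}-h^{F\cup\{c\}}$, so
$$\En_c(h^F)\leq2\En_c(h^F_{-c})+4\|h^{F\cup\{c\}}\|^2.$$
The sum of $\En_c(h^F_{-c})$ over $F\subset U_s\setminus\{c\}$ with
$|F|\leq r$ is independent of the clock of $c$. Moreover,
$\Pr(c\in U_s)\leq\Pr(c\notin U_s)$. Therefore
$$\E\sum_{|F|\leq r}\En(h^F)\leq3W+6r\Phi+4(r+1)a_{r+1}.$$
By the hypothesis and (\ref{eq:l1}), the left side is at least
$\kappa(\Phi-Rb)$. Since $6r\leq\kappa/2$ and $4(r+1)\leq\kappa$,
$$\Phi'\leq-\frac{\kappa}{60}
\left(\Phi-2\cdot4^{-\kappa/12}\|h\|^2-2Rb\right).$$
Integrate from $\Phi(0)=\|h\|^2$. The lemma follows because
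$\E\|Th\|^2\leq a_0(1/2)\leq\Phi(1/2)$. \hfill$\square$

\section{Proof of Theorem \ref{t1}}
We need to replace $\log n$ in Theorem \ref{t:abszz} by roughly
$\log n/\log\Lambda$ when the graph is unbalanced by a factor $\Lambda$.
Two lemmas do this in different ranges.

\begin{lemma}\label{l:moderate}
There is an absolute constant $C$ such that every
$(\delta,\Lambda)$-graph with large side of size $n\geq C$ and
$\log\Lambda\geq C(\log\log n)^2$ satisfies
$$\delta\leq C\,\frac{\log n}{\log\Lambda}\,\log\log n.$$
\end{lemma}

\begin{lemma}\label{l:extreme}
Every $(\delta,\Lambda)$-graph with large side of size $n\geq3$ satisfies
$$\Lambda\leq n^{1/\delta}\left(\delta^\delta\log n\right)^{C\delta}.$$
\end{lemma}

Their proofs come after the deduction of Theorem \ref{t1}.

The norms $\|\cdot\|_p$ increase with $p$, so we may assume that $p=2k$ is
an even integer larger than a suitable absolute constant. A {\em block of
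order $N\geq2$} is an element $f=\sum_{s\in S}a_s(s+s^{-1})$, where $S$ is
dissociated, $|S|\leq N$, and $a_s\geq0$. Write $\sigma^2=\sum_sa_s^2$
and $\alpha=\max_sa_s$.

\begin{lemma}\label{l:block}
Let $f$ be a block of order $N$, and let $v\in{\mathbb C}[G]$ satisfy
$|\supp(v)|\leq N^m$ for an integer $1\leq m\leq2p$. Then
\begin{equation}\label{eq:b1}
\|fv\|_2\leq C\left(\sigma\sqrt{p\log^3p}+N^{1/8}\alpha\right)\|v\|_2.
\end{equation}
If $\log N\geq p^4$, then
\begin{equation}\label{eq:b2}
\|fv\|_2\leq C\left(\sigma\sqrt m+N^{1/8}\alpha\right)\|v\|_2.
\end{equation}
\end{lemma}
{\bf Proof:} Give the edges of color $s$ in $H_S$ the weight $a_s$. Each
of $\sum a_ss$ and $\sum a_ss^{-1}$ acts on $v$ through a subgraph of
$H_S$ with at most $n:=N^{5m}$ vertices. It suffices to bound the norm of
such a subgraph. Let $C_1$ be a large absolute constant.

If $\log N\leq C_1\log^2p$, then $D(n)\leq Cp\log^3p$, and Lemma
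\ref{l:norm} gives (\ref{eq:b1}).

Otherwise put $\Lambda=N^{1/16}$. Then $2D(n)\Lambda\leq N^{1/8}$. If our
subgraph contains no $(\delta,\Lambda)$-graph, Lemmas \ref{l:norm} and
\ref{l:peel} bound its norm by $2\sigma\sqrt\delta+N^{1/8}\alpha$. We
choose $\delta$ as follows.

For $C_1\log^2p<\log N<p^4$, we have $\log\log n\leq6\log p$. Lemma
\ref{l:moderate} applies, and we can take $\delta=\lceil Cp\log p\rceil$.

For $\log N\geq p^4$, take $\delta=160m$. Then $n^{1/\delta}=N^{1/32}$,
and
$$\log\left((\delta^\delta\log n)^{C\delta}\right)
=O(p^2\log p+p\log\log N)<\tfrac1{32}\log N.$$
So Lemma \ref{l:extreme} excludes a $(\delta,\Lambda)$-graph.
\hfill$\square$

\medskip
The triangle inequality would lose a factor depending on the number of
blocks. The next lemma avoids this when their orders are far apart. Put
$K_*=\sqrt{p\log p}$.

\begin{lemma}\label{l:add}
Let $f$ be a block of order $N$ with $\log N\geq p^4$ and
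$\alpha\leq N^{-1/4}$. Let $x=x^*$ have non-negative coefficients,
$x(e)\geq K_*$, and $|\supp(x)|^p\leq N^{1/8}$. Then, with
$\rho=\sigma+N^{-1/8}$,
$$\|x+f\|_p\leq\|x\|_p+CK_*\rho^2+N^{-1/8}.$$
\end{lemma}
{\bf Proof:} For $t\geq0$, let $y=x+tf$ and $K(t)=\|y\|_p$. The function
$K$ is smooth, convex, non-decreasing, and at least $K_*$. For $j\leq k$
we have $\|y^j\|_2\leq K(t)^j$. Put
$$M=\min\left\{k,\left\lceil\log_2p+
k\log_2\frac{K(2t)}{K(t)}\right\rceil\right\}.$$
By convexity,
\begin{equation}\label{eq:M}
M\leq C\left(\log p+ptK'(2t)/K_*\right).
\end{equation}
Write $y^{k-1}=v+v'$, where $v$ collects the words in $x$ and $f$ with at
most $M$ letters $f$. The support of $v$ has size at most
$2^k|\supp(x)|^k(2N)^M\leq N^{3M}$. That of $v'$ has size at most
$N^{3k}$. All coefficients are non-negative, so
$$\|v\|_2\leq K(t)^{k-1},\qquad\|v'\|_2\leq2^{-M}K(2t)^{k-1}.$$
Also $v'=0$ if $M=k$. Applying (\ref{eq:b2}) to $v$ and $v'$ gives
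\begin{equation}\label{eq:fy}
\|fy^{k-1}\|_2\leq C\rho\sqrt M\,K(t)^{k-1}.
\end{equation}

Now differentiate $K^p=\tau(y^p)$. We have
\begin{eqnarray*}
(K^p)'&=&p\,\tau(fy^{p-1})\ \leq\ p\|fy^{k-1}\|_2K^k,\\
(K^p)''&=&p\sum_{i=0}^{p-2}\tau(fy^ify^{p-2-i})\ \leq\
p^2\|fy^{k-1}\|_2^2.
\end{eqnarray*}
For the last inequality, let $P$ be the spectral measure of $y$. The
$i$-th term is the integral of $a^ib^{p-2-i}$ against the positive
symmetric measure $\tau(fP(da)fP(db))$. By the weighted AM--GM inequality,
it is at most $\tau(f^2y^{p-2})$. Together with (\ref{eq:fy}), we obtain
\begin{equation}\label{eq:der}
K'(t)\leq C\rho\sqrt M,\qquad K''(t)\leq Cp\rho^2M/K_*.
\end{equation}

Let $\phi(t)=\rho\sqrt{\log p}+p\rho^2t/K_*$ and
$Z=\sup_{t\geq0}K'(t)/\phi(t)$. This is finite because $K'\leq\|f\|_p$.
Since $K'(2t)\leq2Z\phi(t)$, inequalities (\ref{eq:M}) and (\ref{eq:der})
give $Z^2\leq C(1+2Z)$. Thus $K'\leq C\phi$.

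If $\rho\geq\log p/\sqrt p$, then
$K(1)-K(0)\leq C\phi(1)\leq Cp\rho^2/K_*$, which is enough. Otherwise
(\ref{eq:M}) gives $M\leq C\log p$ for $t\leq1$. Hence
$K''\leq CK_*\rho^2$ on $[0,1]$. The coefficients of $x$ sum to at most
$|\supp(x)|^{1/2}K(0)$, so
$$K'(0)=\frac{\tau(fx^{p-1})}{K(0)^{p-1}}
\leq2\alpha|\supp(x)|^{p/2}\leq N^{-1/8}.$$
Taylor's formula completes the proof. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{t1}:} Normalize $\sum|a_s|^2=1$.
Expanding the trace shows that $\|\sum a_ss\|_p\leq\|f\|_p$, where
$f=\sum|a_s|(s+s^{-1})$. List the coefficients in decreasing order of
absolute value; the $i$-th is at most $i^{-1/2}$. Let $N_j=2^{2^j}$. Write
$f=\sum_{j\geq0}f_j$, where $f_0$ contains the first two terms, and $f_j$
contains those with $N_{j-1}<i\leq N_j$. Then $f_j$ is a block of order
$N_j$. Its parameters satisfy $\sum_j\sigma_j^2=1$, and
$\alpha_j\leq N_j^{-1/4}$ for $j\geq1$.

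There are $O(\log p)$ indices with $\log N_j<p^4$. For each of them, apply
(\ref{eq:b1}) successively to $v=e,f_j,\ldots,f_j^{k-1}$ to bound
$\|f_j\|_p^k=\|f_j^k\|_2$. By the Cauchy--Schwarz inequality, these blocks
contribute at most
$$C\sum_j\left(\sigma_j\sqrt{p\log^3p}+N_j^{1/8}\alpha_j\right)
\leq C\sqrt p\,\log^2p.$$

Split the other indices into residue classes modulo
$r=\lceil\log_2(16p)\rceil$. For one class, start with $x=K_*e$ and add
its blocks in increasing order. Just before $f_j$ is added, either
$|\supp(x)|=1$ or
$$|\supp(x)|^p\leq N_{j-r}^{2p}\leq N_j^{1/8}.$$
So Lemma \ref{l:add} applies at every step. The sum of the blocks in the
class therefore has $p$-norm at most $CK_*$. All classes together
contribute at most $CrK_*\leq C\sqrt p\,\log^{3/2}p$. \hfill$\square$

\medskip
It remains to prove Lemmas \ref{l:moderate} and \ref{l:extreme}. In each
proof we build a periodic random walk that rarely repeats a color, and
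close it up using expansion. We obtain the expansion by maximizing a
density penalized by size. This idea goes back to Koml\'os and
Szemer\'edi \cite{ks}, and is also used in \cite{abszz}.

\medskip
\noindent{\bf Proof of Lemma \ref{l:moderate}:} We may assume that
$\Lambda$ is an integer; note $\Lambda\leq n$. Fix a large absolute
constant $C_2$, and take the constant in the statement much larger.
Suppose the conclusion fails. After deleting edges, every vertex of $B$
has degree exactly
$$\delta=\left\lceil C_2\log n\log\log n/\log\Lambda\right\rceil
\leq\log n.$$
Split the vertices of $A$ so that their degrees are at most
$\delta\Lambda$. Now $|A|\leq2n/\Lambda$, there are at most $3n$ vertices,
and there are at most $\delta n$ colors.

{\em Step 1: choosing the weights.} Let $\mu(x,y)=xy/(x+y)$, with
$\mu(0,0)=0$. For a non-negative weight $w$ on the vertices, put
$$\Gamma(w)=\sum_{ab}\mu(w_b,w_a/\Lambda),$$
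where the sum is over edges with $a\in A$ and $b\in B$. Let
$\lambda=\delta/(16\log3n)$. Choose a probability measure $\pi$ maximizing
$\Gamma(\pi)+\lambda\sum_v\pi_v\log\pi_v$. The weight $w_b=1/(4n)$,
$w_a=\Lambda/(4n)$ has total mass at most $1$, and $\Gamma(w)=\delta/8$.
Comparing $\pi$ with its normalization gives $\Gamma(\pi)\geq\delta/16$.

Restrict the graph to the support of $\pi$, and set
$q_{ab}=\mu(\pi_b,\pi_a/\Lambda)$. Then (\ref{eq:rates}) holds. Each color
class has total $q$-weight at most $1/\Lambda$, since it is a matching. We
adopt the notation of Section 2.2.

Let $\|h\|=1$, and write $\Ent(h^2)=\sum_v\pi_vh(v)^2\log h(v)^2$. By
Lagrange multipliers, $\partial_v\Gamma(\pi)+\lambda\log\pi_v$ does not
depend on $v$. By homogeneity,
$\sum_v\pi_v\partial_v\Gamma(\pi)=\Gamma(\pi)$. Comparing $\pi$ with
$\pi h^2$ therefore gives
$$\lambda\Ent(h^2)\leq
\sum_v\pi_vh(v)^2\partial_v\Gamma(\pi)-\Gamma(\pi h^2).$$
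For an edge $ab$, put $x=h(b)^2$, $y=h(a)^2$, and
$z=\pi_b/(\pi_b+\pi_a/\Lambda)$. Its contribution to the right side is
zero if $x=y=0$. Otherwise it is
$$q_{ab}\frac{z(1-z)(x-y)^2}{zx+(1-z)y}\leq q_{ab}\frac{(x-y)^2}{x+y}
\leq2q_{ab}(h(a)-h(b))^2.$$
We have proved the logarithmic Sobolev inequality
$\lambda\Ent(h^2)\leq2\En(h)$. We use two standard consequences
(cf.\ \cite{dsc}). With $\kappa=\frac\lambda4\log\Lambda$, every $h$
satisfies
\begin{equation}\label{eq:nash}
\En(h)\geq\lambda\Var(h),\qquad
\En(h)\geq\kappa\left(\|h\|^2-\sqrt\Lambda\,\|h\|_1^2\right).
\end{equation}
The first follows by expanding around $h=\1$. The second follows from
Jensen's inequality, which gives $\Ent(h^2)\geq\log(1/\|h\|_1^2)$ when
$\|h\|=1$. Note that
$$C_2\log\log n/128\leq\kappa\leq C_2\log\log n.$$

{\em Step 2: mixing.} Let $T$ be the product of the $Q_c$ in any order.
For a function $h$ of mean zero, let $h_c$ be the function obtained just
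before $Q_c$ is applied. Put $\Sigma=\sum_c\En_c(h_c)$. By
(\ref{eq:diss1}), $\|Th\|^2\leq\|h\|^2-\eta\Sigma$.

Let $\xi_v=\max_c|h_c(v)-h(v)|$. Summing the successive changes at $v$
and using the Cauchy--Schwarz inequality with (\ref{eq:rates}), we get
$\sum_v\pi_v\xi_v^2\leq2\eta^2\delta\Sigma$. Consequently
$$\lambda\|h\|^2\leq\En(h)\leq3\Sigma+3\delta\sum_v\pi_v\xi_v^2
\leq4\delta^2\Sigma.$$
Thus $\|Th\|^2\leq(1-1/(C\log^2n))\|h\|^2$. Let $\Pi$ be the projection
onto the constants, and let $t=\lceil\log^4n\rceil$. Then
\begin{equation}\label{eq:mix}
\|T^t-\Pi\|\leq n^{-10}.
\end{equation}

{\em Step 3: choosing the order.} Let $J_c$ be the off-diagonal part of
$Q_c$, and let $j_c=J_c\1$. Then
$$\|j_c\|^2\leq\|j_c\|_1\leq1/\Lambda,\qquad\sum_c\|j_c\|_1\leq\delta.$$
Let $T_c$ be the product of the factors strictly between the two
occurrences of $Q_c$ in $T^2$. If the order in $T$ is uniformly random, so
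is the order in $T_c$. Removing the color $c$ lowers $\En(h)$ by at most
$2\|h\|^2$. By (\ref{eq:nash}), Lemma \ref{l:random} applies with
parameters $\kappa/2$ and $2\sqrt\Lambda$. It gives
$$\E\|T_cj_c\|^2\leq
C\left(e^{-\kappa/240}+\delta^\kappa\Lambda^{-1/2}\right)\|j_c\|_1
\leq(\log n)^{-22}\|j_c\|_1.$$
Here we used $\delta^\kappa\leq\exp(C_2(\log\log n)^2)\leq\Lambda^{1/4}$.
We can therefore fix an order for which
\begin{equation}\label{eq:order}
\sum_c\|j_c\|\,\|T_cj_c\|\leq(\log n)^{-10}.
\end{equation}

{\em Step 4: closing the walk.} Consider closed trajectories through $4t$
rounds of the factors of $T$. Weight each by the product of its transition
probabilities. By (\ref{eq:mix}), their total weight is
$\tr(T^{4t})=1+o(1)$.

Those which move along color $c$ in two specified rounds have weight
$\tr(J_cWJ_cW')$, where $W,W'$ are the products over the two intervening
arcs. The longer one, say $W'$, contains $T^t$. The other ends with $T_c$.
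This weight is at most
$$\langle j_c,Wj_c\rangle+3n^{-9}\leq\|j_c\|\,\|T_cj_c\|+3n^{-9}.$$
Sum over the colors and the $O(\log^8n)$ pairs of rounds. By
(\ref{eq:order}), the trajectories repeating a color have weight $o(1)$.

Finally, consider trajectories which never move. For each $v$, every edge
has an endpoint other than $v$, so
$\delta/16\leq\Gamma(\pi)\leq\delta(1-\pi_v)$. Applying (\ref{eq:nash}) to
the indicator of $v$ gives $\sum_uq_{uv}/\pi_v\geq\lambda/16$. These
trajectories thus have weight at most $3n\exp(-\eta\lambda t/4)=o(1)$.

Some closed trajectory therefore moves and repeats no color. It contains a
rainbow cycle, a contradiction. \hfill$\square$

\medskip
The next proof uses a walk that cycles through several partitions of a
set. Such walks were used to find tight cycles in hypergraphs by Sudakov
and Tomon \cite{st} and by Letzter \cite{letzter}.

\medskip
\noindent{\bf Proof of Lemma \ref{l:extreme}:} The case $\delta=1$ is
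trivial, so assume $\delta\geq2$. Choose and number $\delta$ edges at each
$b\in B$. Let $c_i(b)$ be the color of the $i$-th one. An {\em $i$-line}
is a class of points of $B$ whose $i$-th edges have the same endpoint in
$A$. For each $i$ there are at most $n/\Lambda$ such lines, and $c_i$ is
injective on each.

Put $M=(\delta^\delta\log n)^{C_3}$, with $C_3$ a large absolute constant.
To each $b$ we attach a digraph on $\{1,\ldots,\delta\}$. For $i\neq j$,
it has the arc $i\to j$ if $c_j$ takes the value $c_j(b)$ on at most a
$1/M$ fraction of the $i$-line of $b$. This digraph has either a
topological order or a directed cycle. There are at most $3\delta^\delta$
orders and cycles. So one of them is shared by a set $B'$ of at least
$n/(3\delta^\delta)$ points.

{\em Case 1: the points of $B'$ share an order.} Renumber so that all arcs
go from smaller to larger indices. For $j<i$, the function $c_j$ takes at
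most $M$ values on the points of $B'$ in any one $i$-line. For each $i$,
partition $B'$ into {\em cells} according to the $i$-line and the values
of $c_1,\ldots,c_{i-1}$. In total there are at most
$\delta M^\delta n/\Lambda$ cells.

Let $h=\Lambda/(3\delta^{\delta+1}M^\delta)$. Whenever a nonempty cell has
fewer than $h$ remaining points, delete them. Fewer than $|B'|$ points are
deleted in all. Among the surviving points, every value of
$(c_1,\ldots,c_{i-1})$ extends to at least $h$ values of
$(c_1,\ldots,c_i)$. Hence $n\geq h^\delta$, which is the required bound.

{\em Case 2: the points of $B'$ share a cycle.} Say the cycle is
$1\to2\to\cdots\to g\to1$. We will find a rainbow cycle. Below, $\ell$
ranges over the $i$-lines with $i\leq g$, and lines with different indices
count as different. Let $\theta=1/(24\delta^{\delta+1})$,
$\epsilon=1/\log n$, and
$$w(X)=\sum_\ell\min\{|\ell\cap X|,\theta|\ell|\}.$$
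Choose a nonempty $X\subset B'$ maximizing $|X|^{1-\epsilon}/w(X)$. Since
$w(B')\leq\theta gn\leq|B'|/8$, we have $|X|/w(X)\geq8n^{-\epsilon}>1$.
It follows that
\begin{equation}\label{eq:mindeg}
|\ell\cap X|>\theta|\ell|\quad\mbox{ whenever }\ell\cap X\neq\emptyset.
\end{equation}
Otherwise, deleting $\ell\cap X$ would leave a nonempty set and lower $w$
by at least $|\ell\cap X|$. This would increase the maximized ratio.

Let $X=Y\cup Z$ be a partition with $0<|Y|\leq|Z|$. Maximality gives
$w(Y)\geq2^\epsilon w(X)|Y|/|X|$ and $w(Z)\geq w(X)|Z|/|X|$. Since
$w(X)\geq\theta|X|$,
$$\sum_\ell\min\{|\ell\cap Y|,|\ell\cap Z|\}\geq w(Y)+w(Z)-w(X)
\geq\theta\epsilon|Y|/2.$$
Let $P_i$ be the orthogonal projection on ${\mathbb R}^X$ which averages
over each $i$-line. The chain $\bar P=\frac1g\sum_iP_i$ has conductance at
least $\theta\epsilon/(4g)$. By Cheeger's inequality \cite{sj}, its
spectral gap is at least $\gamma=\frac12(\theta\epsilon/4g)^2$.

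Let $T=P_1\cdots P_g$. Take $u_0$ of mean zero, and let $u_1,\ldots,u_g$
be its successive images under the factors of $T$. For each $i$, some
$u_j$ lies in the range of $P_i$. Thus
$$\|u_0\|^2-\|Tu_0\|^2=\sum_j\|u_j-u_{j-1}\|^2
\geq\frac1g\max_i\|u_0-P_iu_0\|^2\geq\frac\gamma g\|u_0\|^2.$$
For $t=\lceil2g\gamma^{-1}\log2n\rceil$, all entries of $T^t$ therefore
lie between $1/(2|X|)$ and $3/(2|X|)$.

Start at a uniform point of $X$ and take $m=4tg$ steps, using
$P_1,\ldots,P_g$ cyclically. Each step passes through a vertex of $A$. A
point $b$ reached by $P_i$ contributes the two distinct colors $c_i(b)$
and $c_{i+1}(b)$, with indices modulo $g$. The arc $i\to i+1$ is present
at every point of $X$. In particular, the lines meeting $X$ have at least
$M$ points. By (\ref{eq:mindeg}), given the past, each of the two colors
takes any specified value with probability at most $1/(\theta M)$.

Now condition the walk to be closed. Any two positions lie in a cyclic arc
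of at most $m/2$ steps, whose complement contains $T^t$. The conditioned
law of this arc is at most $3$ times its law in the stationary walk. The
probability that some color repeats is therefore at most
$12m^2/(\theta M)$. This is less than $1$ if $C_3$ is large. We obtain a
rainbow cycle, so Case 2 cannot occur. \hfill$\square$

\section{The Gaussian bound}
Let $H$ be admissible with maximum degree at most $d$, and let $W$ be its
adjacency operator. Here $\|\cdot\|$ is the Euclidean norm, and
$\|\cdot\|_\infty$ is the largest absolute value of an entry. Fix $k$ and
put $\epsilon=1/(16k)$. We split each step of a walk according to its
effect on the size of the support. This leads to the sequences of
parentheses familiar from the trace method \cite{fk}.

\begin{lemma}\label{l:ladder}
Let $0\leq\ell\leq2k$ be an integer, and let $0\leq\zeta\leq1/4$. If $d$
is large and $|\supp(v)|\leq d^{\ell+\zeta}$, then $Wv=v^++v^-+v^0$, where
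\begin{align*}
\|v^+\|&\leq\sqrt{(\ell+1)d}\,\|v\|,&
\|v^+\|_\infty&\leq(\ell+1)\|v\|_\infty,\\
\|v^-\|&\leq\sqrt{\ell d}\,\|v\|,&
\|v^-\|_\infty&\leq d\|v\|_\infty,\\
\|v^0\|&\leq o(\sqrt d)\|v\|.
\end{align*}
The supports of $v^+$ and $v^0$ have size at most $d^{\ell+1+\zeta}$. That
of $v^-$ has size at most $d^{\ell-1+\zeta+2\epsilon}$.
\end{lemma}
{\bf Proof:} In the double cover of $H$, consider the graph between
$X=\supp(v)$ and its neighborhood $Y$. Then $|Y|\leq d^{\ell+1+\zeta}$.
Put $\Lambda=d^{1-\epsilon}$. Both $(\ell+1+\zeta)/(\ell+2)$ and
$(\ell+\zeta)/(\ell+1)$ are at most $1-2\epsilon$. By Lemma
\ref{l:extreme}, we may apply Lemma \ref{l:peel} with $\delta_1=\ell+2$
and $\delta_2=\ell+1$.

Call a vertex of $Y$ {\em heavy} if its degree in $E_2$ is at least
$\Lambda$. There are at most $\ell|X|/\Lambda$ heavy vertices. Let $v^+$
be the contribution of $E_1$ to $Wv$. Let $v^-$ be the contribution of the
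edges of $E_2$ at heavy vertices. The bounds on these two vectors follow
from Lemma \ref{l:norm} and the degree bounds. The remaining edges form a
graph of maximum degree at most $d^{1-\epsilon+o(1)}$. Its norm is
$o(\sqrt d)$, by the second part of Lemma \ref{l:norm}. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{t2}:} Let $v$ be the indicator of the
given vertex $x$. Start with $\ell=\zeta=0$, and apply Lemma
\ref{l:ladder} repeatedly for $2k$ steps. The symbols $+$ and $0$ raise
$\ell$ by one. The symbol $-$ lowers $\ell$ by one and raises $\zeta$ by
$2\epsilon$; it gives the zero vector when $\ell=0$. Throughout,
$\zeta\leq4k\epsilon=1/4$. This expresses $W^{2k}v$ as a sum of at most
$3^{2k}$ vectors, indexed by words in $\{+,-,0\}$. We bound their entries
at $x$.

A word containing $0$ contributes $o(d^k)$, by the Euclidean bounds. A
word in $\{+,-\}$ with fewer than $k$ symbols $-$ contributes
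$O(d^{k-1})$, by the bounds on $\|\cdot\|_\infty$. Every other word giving
a nonzero vector is a balanced sequence of parentheses. Match each step
from $\ell-1$ to $\ell$ with its corresponding step down. The word then
contributes at most
$$d^k\prod_{\rm down\ steps}\ell,$$
where $\ell$ is the height before the step.

This product counts the ways to pair every $-$ with a distinct earlier
$+$. Its sum over the balanced words is the number of perfect matchings of
$2k$ points, which is $(2k-1)!!$. Hence
$W^{2k}(x,x)\leq((2k-1)!!+o(1))d^k$. \hfill$\square$

\end{document}
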